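# Closed totally geodesic surfaces of every genus in hyperbolic knot complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Menasco and Reid conjectured that no hyperbolic knot complement in $S^3$ contains a closed embedded totally geodesic surface. Four counterexamples were found by computer search in 2025. We prove that there are infinitely many, lying in infinitely many commensurability classes. Every genus $g\ge2$ occurs, and one knot complement can contain any number of disjoint such surfaces with prescribed genera. The same holds for knots in every closed orientable 3-manifold. The proof uses no machine computation.

## 1. Introduction

Menasco and Reid [MR] conjectured that a hyperbolic knot complement in $S^3$ never contains a closed embedded totally geodesic surface. This is Problem 1.76 in Kirby's list, and it has been verified for many classes of knots. The main results in the other direction are the following.

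- Leininger [L] constructed two-component link complements containing such surfaces, and knot complements containing closed embedded surfaces with arbitrarily small principal curvatures. He also recorded Reid's question of whether the conjecture fails in some homology sphere.
- DeBlois [D] constructed infinitely many examples in rational homology spheres, with the ambient manifold varying.
- DeBlois, Gharagozlou and Hoffman [DGH] disproved the conjecture. A computer search through covers of prism orbifolds gave four knots in $S^3$, in two commensurability classes.

To my knowledge these four are the only counterexamples previously known. Even if the closed surface is only required to be immersed, [DGH] list just three further knots.

**Theorem A.** *Let $M$ be a closed connected orientable 3-manifold, for example $S^3$, and let $g_1,\dots,g_r\ge2$. There are infinitely many hyperbolic knots $K\subset M$, with pairwise incommensurable complements, such that $M\setminus K$ contains pairwise disjoint closed embedded totally geodesic surfaces of genera $g_1,\dots,g_r$.*

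We can also prescribe the geometry of the regions that the surfaces bound. A *turnover* is a hyperbolic 2-orbifold that is a sphere with three cone points.

**Theorem B.** *Let $M$ be as above, and let $X_1,\dots,X_r\subset M$ be disjoint compact 3-dimensional submanifolds. Suppose that each $X_i$ embeds in $S^3$ and carries a hyperbolic metric whose boundary is connected, totally geodesic, and isometric to a finite cover of a turnover.*

*Then there are infinitely many knots $K\subset M\setminus\bigcup X_i$ such that the given metrics extend to a complete finite-volume hyperbolic metric on $M\setminus K$. The complements can be chosen pairwise incommensurable.*

The construction generally produces further closed totally geodesic surfaces, and we do not control their total number.

**The method.** A turnover has a unique hyperbolic structure, and so does the thrice-punctured sphere $P$. Hence if a 3-manifold covers an orbifold with such boundary components, the metric on its geodesic boundary is known in advance. This rigidity is also used in [L] and [DGH].

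We cut $M\setminus\bigcup X_i$ into two pieces along a surface that will meet $K$ in many points. Each piece, with $K$ removed, covers its own orbifold. The two coverings restrict to *different* maps from the punctured surface to $P$, which induce the same metric. This difference lets us join all the arcs into one knot. The main work is to show that the topology of each piece can be prescribed arbitrarily.

That step is in the spirit of the branched covering theorems of Hilden, Montesinos and Berstein–Edmonds (see [BE]). It uses Montesinos's idea of realizing surgery by twisting the branch set [Mo]. Isometries of a geodesic boundary that do not extend over the manifold were used for links by Chesebro and DeBlois [CD].

## 2. Quoted results

We work in the PL category. A compact connected orientable 3-manifold with nonempty boundary is *excellent* if it is irreducible, boundary-irreducible, atoroidal, anannular, and not a ball. Compact hyperbolic manifolds with nonempty totally geodesic boundary are excellent.

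**(M1)** [My, Theorem 1.1]. A nonempty union of disjoint proper arcs in a ball is homotopic, rel endpoints, to one with excellent exterior.

**(M2)** [My, Lemma 2.1]. Let $F$ be a proper two-sided surface in a compact connected orientable 3-manifold $W$ with boundary, and let $W'$ be $W$ split along $F$. Suppose that:

- every component of $F$ has negative Euler characteristic;
- every component of $W'$ is excellent;
- the boundary circles of both copies of $F$ are essential in $\partial W'$.

Then $W$ is excellent. (Myers asks that the copies of $F$ and their complement in $\partial W'$ be incompressible. This follows from our hypotheses.)

**(H)** (Thurston, Mostow–Prasad; see [Mor], [FP], [HHMP, §2].) Let $W$ be excellent. Let $Q\subset\partial W$ be a union of disjoint annuli such that every component of $\partial W\setminus Q$ has negative Euler characteristic. Then $W\setminus Q$ has a complete finite-volume hyperbolic metric with totally geodesic boundary. For any pair with such a metric, each self-homeomorphism is homotopic to an isometry through maps preserving the boundary and the cusps.

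**(LW)** (Relative Lickorish–Wallace theorem; see [R].) Two compact connected oriented 3-manifolds with identified oriented boundaries are related, rel boundary, by integral surgery on a link. An integral surgery on a knot amounts to cutting along an annulus with that core and regluing by a single left or right Dehn twist.

**(Θ)** ([Ki]; [Th, §3.3].) Kinoshita's theta-curve $\Theta\subset S^3$, also called Thurston's knotted Y, has all three of its cycles unknotted. Its exterior $X_\Theta$ is hyperbolic with totally geodesic boundary of genus two. It is glued from two regular truncated tetrahedra with dihedral angles $\pi/6$.

## 3. Reduction to a realization theorem

### A surface that covers $P$ in two ways

Write $P=\mathbb H^2/\Gamma_0(4)$. Its cusps $0,\frac12,\infty$ have widths $4,1,1$. For a punctured surface $S$, let $\bar S$ be the closed surface obtained by filling in the cusps as marked points. Given a covering $S\to P$, call a cusp of $S$ *thin* if its local degree is one, and *thick* otherwise.

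**Lemma 3.1.** *For every $k\ge1$ there are a connected hyperbolic surface $S$ and locally isometric coverings $p_1,p_2\colon S\to P$ of degree $d=16k$ with the following properties.*

1. *For both coverings, the cycle types over $0,\frac12,\infty$ are $16^k$, $16^k$ and $4^{2k}1^{8k}$.*
2. *The cusps of $S$ form three sets $E_-,E_0,E_+$, each of size $4k$. The thick cusps of $p_1$ are $E_-$, and those of $p_2$ are $E_+$.*

*Proof.* The natural covering $p\colon S_0=\mathbb H^2/\Gamma_0(64)\to P$ has degree 16. For $0\le j\le6$, the surface $S_0$ has $\varphi(\gcd(2^j,2^{6-j}))$ cusps of denominator $2^j$, each of width $64/\gcd(64,4^j)$ (see [DS, §3.8]). This gives the table below.

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| number of cusps | 1 | 1 | 2 | 4 | 2 | 1 | 1 |
| image under $p$ | $0$ | $\frac12$ | $\infty$ | $\infty$ | $\infty$ | $\infty$ | $\infty$ |
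| local degree | 16 | 16 | 4 | 1 | 1 | 1 | 1 |

The Fricke involution $z\mapsto-1/(64z)$ induces an isometry $\omega$ of $S_0$ that exchanges the columns $j$ and $6-j$.

Since $\chi(S_0)=-16$ and there are 12 cusps, $\bar S_0$ has genus three. Take a connected unbranched $k$-fold cover of $\bar S_0$ and restrict it to $q\colon S\to S_0$. Put $p_1=pq$ and $p_2=p\omega q$. Let $E_-,E_0,E_+$ be the cusps over $j<3$, $j=3$ and $j>3$ respectively. ∎

### The realization theorem

A *pairing* of a set is a partition of it into two-element subsets.

**Theorem 3.2.** *Let $T_1,\dots,T_r$ be turnovers, where $r\ge0$, and let $n$ be an odd prime. Let $k$ be divisible by $6$, by $n$, and by all cone orders of the $T_i$. Let $S\to P$ be either covering of Lemma 3.1, and let $F_i\to T_i$ be coverings of degree $d=16k$ by closed, possibly disconnected, surfaces. Let $Z$ be any compact connected oriented 3-manifold with*
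$$\partial Z=\bar S\sqcup F_1\sqcup\dots\sqcup F_r .$$

*Then there is a pairing of the thick cusps with the following property. For every pairing of the thin cusps, there is a union $t\subset Z$ of disjoint proper arcs such that:*

1. *the arcs join the marked points of $\bar S$ according to the two pairings;*
2. *$Z\setminus t$ has a complete finite-volume hyperbolic metric with totally geodesic boundary, inducing on $S$ and on the $F_i$ the metrics pulled back from $P$ and the $T_i$;*
3. *the invariant trace field of $Z\setminus t$ contains $\cos(2\pi/n)$.*

Sections 4–7 prove this theorem. We first deduce the main results.

*Proof of Theorem B.* Let $\partial X_i\to T_i$ have degree $d_i$. Fix an odd prime $n$, and choose $k$ as in Theorem 3.2 and also divisible by every $d_i$.

In disjoint balls of $M\setminus\bigcup X_i$, place $d/d_i-1$ further copies of each $X_i$, and a handlebody $Z_2$ whose boundary is identified with $\bar S$. Let $Z_1$ be the closure of the complement of $Z_2$ and of all copies of the $X_i$, including the original ones. It is connected, because each removed piece has connected boundary. Let $F_i$ be the union of the $d/d_i$ copies of $\partial X_i$.

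Apply Theorem 3.2 to $Z_1$ with $p_1$, and to $Z_2$ with $p_2$ and no turnovers. We are given a pairing of $E_-$ in $Z_1$ and a pairing of $E_+$ in $Z_2$. We may choose the pairing of $E_0\cup E_+$ in $Z_1$ and the pairing of $E_0\cup E_-$ in $Z_2$.

Write $E_0=\{b_1,\dots,b_{4k}\}$. Start with the pairs $b_1b_2,\ b_3b_4,\dots$ in $Z_1$ and $b_2b_3,\dots,b_{4k}b_1$ in $Z_2$. Together they form one cycle. If the given pairs of $E_+$ are $c_jc_j'$ for $1\le j\le2k$, replace the pair $b_1b_2$ by
$$b_1c_1,\quad c_1'c_2,\quad\dots,\quad c_{2k}'b_2 .$$
Splice the given pairs of $E_-$ into $b_2b_3$ in the same way. The result is a single cycle through all the marked points. So the corresponding arcs $t_1\subset Z_1$ and $t_2\subset Z_2$ form a knot $K$.

The metrics on $Z_1\setminus t_1$, on $Z_2\setminus t_2$ and on the copies of the $X_i$ agree along their totally geodesic boundaries. They therefore glue to a complete finite-volume hyperbolic metric on $M\setminus K$.

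The invariant trace field of $M\setminus K$ contains that of $Z_1\setminus t_1$, so its degree is at least $(n-1)/2$. This field is a number field and a commensurability invariant [MaR, Chapter 3]. Letting $n$ grow gives infinitely many commensurability classes. ∎

*Proof of Theorem A.* The surface $\partial X_\Theta$ is triangulated by equilateral triangles with angles $\pi/6$, so it covers the $(2,3,12)$ turnover.

For $g\ge2$, the $(g-1)$-fold cyclic cover of $S^3$ branched over a cycle of $\Theta$ is again $S^3$, since that cycle is unknotted. The preimage of $\Theta$ is a connected graph, whose exterior is an unbranched $(g-1)$-fold cover of $X_\Theta$. This exterior lies in $S^3$, and its geodesic boundary is connected, has genus $g$, and covers a turnover.

Place these manifolds for $g=g_1,\dots,g_r$ in disjoint balls of $M$, and apply Theorem B. ∎

## 4. Branched covers with the required boundary

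Fix the data of Theorem 3.2. Branched covers are described by their monodromy, and permutations act on the right. Let $C$ be the set of permutations of cycle type $4^{2k}1^{8k}$. It generates the simple group $\mathrm{Alt}(d)$.

### The branch graph

Let $B$ be $S^3$ minus $r+1$ open balls. Identify its boundary spheres with $\bar P,T_1,\dots,T_r$, each with three marked points. The given coverings form a branched cover $\partial Z\to\partial B$. After composing on some components with reflections of $P$ or $T_i$, we may assume that it preserves orientation.

Define a graph $\Lambda$ as follows.

- An edge called a *stem* starts at each marked point. A stem starting on $T_i$ is labelled by the cone order. The three stems starting on $\bar P$ are unlabelled and are called *free*.
- Each of these stems ends at a trivalent vertex, called a *fork*. There is also one extra stem, labelled $n$, with a fork at each end.
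- The other two edges at each fork are called *twigs* and are labelled 2.
- Each twig ends at the vertex $v_1$ of its own *plug*. A plug has vertices $v_1,v_2,v_3$. It has an edge $v_1v_2$ labelled 2, an edge $v_1v_3$ labelled 3, and two edges $v_2v_3$ labelled 2 and 3.

Embed $\Lambda$ properly in $B$ so that each plug lies in a ball whose boundary meets $\Lambda$ in just one point, on its twig. Let $e$ be the free stem starting at $\infty$. From now on we will change the embedding of $e$ away from its ends, but never the rest of $\Lambda$.

Assign the cycle type $a^{d/a}$ to each edge labelled $a$, and the types of Lemma 3.1 to the free stems. All these types are even permutations. Each has an odd permutation in its centralizer, so each forms a single conjugacy class of $\mathrm{Alt}(d)$.

We also fix a degree $d$ cover near each trivalent vertex, with these cycle types.

- The vertices of a plug have labels $(2,2,3)$, $(2,2,3)$ and $(2,3,3)$. The corresponding rotation groups have orders 6, 6 and 12. Use copies of the quotient map of a ball by that group.
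- At a fork, each cycle length $\ell$ of the stem occurs an even number of times. For every two $\ell$-cycles, use the quotient map of a ball by the dihedral rotation group of order $2\ell$.

Call a branched cover $f\colon Z'\to B$ *admissible* if:

- it is branched over $\Lambda$, for some embedding of $e$;
- it agrees with the specified covers over $\partial B$ and near the vertices;
- its monodromy group is $\mathrm{Alt}(d)$.

Then $Z'$ is a connected oriented manifold with $\partial Z'=\partial Z$. The preimage of the free stems is a union $t(f)$ of disjoint proper arcs. Each arc consists of two lifts of one stem, with equal local degrees, meeting over the fork. So $t(f)$ pairs thin cusps with thin cusps and thick cusps with thick cusps. We call this the *pairing of $f$*.

The plugs are there to ensure the following.

**Lemma 4.1.** *For any embedding of $e$, the group $\pi_1(B\setminus\Lambda)$ is normally generated by a meridian of $e$ together with the elements $m^a$, where $m$ is a meridian of an edge labelled $a$.*

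*Proof.* Consider the quotient by these elements. Killing the meridian of $e$ erases $e$. Each twig then meets a sphere that misses the rest of the graph in exactly one point, so its meridian dies. The relations at the forks now kill the meridians of all stems.

At the vertex $v_1$ of a plug, the other two meridians become mutually inverse. Their orders divide 2 and 3, so both die. The same argument at $v_2$ kills the last two meridians of the plug. Since $B$ is simply connected, the quotient is trivial. ∎

### Existence

A branched cover of a sphere is recorded by a tuple of permutations with product 1. Three moves on tuples are realized by branched covers of $S^2\times I$: the *Hurwitz move* $(g,h)\leftrightarrow(h,h^{-1}gh)$, and the *birth* or *death* of an adjacent pair $(g,g^{-1})$.

The next lemma is a version of the Conway–Parker argument (see [FV, Appendix]).

**Lemma 4.2.** *A tuple in $C$ with even length and product 1 can be reduced to the empty tuple by these moves, using only entries in $C$.*

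*Proof.* Arbitrary words in $C$, modulo the moves, form a group $U$ with generators $[c]$. Multiplication gives a surjection $U\to\mathrm{Alt}(d)$, written $u\mapsto\bar u$, and
$$u^{-1}[c]u=[\bar u^{-1}c\bar u]. \tag{1}$$
So the kernel is central.

All generators are conjugate to one another and to their inverses. Hence the commutator subgroup $U'$ consists exactly of the words of even length. It surjects onto $\mathrm{Alt}(d)$, so $U$ is generated by $U'$ and central elements. Therefore $U'$ is perfect.

By Schur's theorem, a perfect central extension of $\mathrm{Alt}(d)$, for $d\ge8$, is either $\mathrm{Alt}(d)$ or its double cover. The latter lies in a double cover of $\mathrm{Sym}(d)$, in which lifts of disjoint odd permutations anticommute [HH].

Let $c\in C$. Let $z$ be the product of one 4-cycle of $c$ and a transposition of two fixed points of $c$. Then $z$ is even and commutes with $c$. In the double cover, the commutator of their lifts is $(-1)^{2k-1}(-1)^{2k}=-1$. In $U$, their lifts commute by (1). Thus $U'\cong\mathrm{Alt}(d)$, which proves the lemma. ∎

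A *band* is an embedded rectangle in $\operatorname{int}B$ that meets the branch set exactly in two opposite sides, its *ends*. The ends will always lie on strands with monodromy in $C$. A band has a neighbourhood $D=D^2\times I$ that meets the branch set in two vertical strands. Its *type* is the pair $(\sigma,\tau)$ of monodromies of the two standard meridians in $D^2$, up to simultaneous conjugation.

Suppose that the monodromy group is $\mathrm{Alt}(d)$. We will use two observations.

- Rerouting a band changes the identification of the fibres at its ends by an arbitrary even permutation. So between any two such strands there are bands of every type in $C\times C$.
- Loops can be pushed off $D$. So a modification of the cover inside $D$ cannot make the monodromy group smaller.

**Proposition 4.3.** *There is a pairing of the thick cusps which, together with any pairing of the thin cusps, is the pairing of an admissible cover.*

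*Proof.* **Step 1: a cover with extra branch curves.** Take the removed balls and small balls about the trivalent vertices. Join them in a tree pattern by arcs missing $\Lambda$. A regular neighbourhood of the union is a ball $B_0\subset S^3$, and the specified covers extend over $B\cap B_0$.

Sweep out the complementary ball by concentric spheres, starting from $\partial B_0$. The part of $\Lambda$ in this ball is a sequence of crossings, births and deaths. We extend the cover along the sweep, allowing extra branch points with monodromy in $C$. We keep the extra entries at the right end of the tuple. The move $(c,g)\to(g,g^{-1}cg)$ takes them there without changing the entries belonging to $\Lambda$.

At a crossing, perform a Hurwitz move. At a birth, insert a pair $(g,g^{-1})$ of the assigned cycle type. At a death, the two entries have the same cycle type. They can therefore be made mutually inverse by conjugating one of them by a product of elements of $C$. Conjugation by $c\in C$ is achieved by
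$$(g)\to(g,c,c^{-1})\to(c,\,c^{-1}gc,\,c^{-1}).$$

After the last death, what remains is a tuple in $C$ of even length and product 1. Lemma 4.2 completes the cover. It is branched over $\Lambda$ and a link $L$ whose meridians have monodromy in $C$. By adding small split unknots to $L$, we make the monodromy group all of $\mathrm{Alt}(d)$.

**Step 2: absorbing $L$.** Join a component of $L$ to $e$ by a band of type $(\sigma,\sigma^{-1})$, and replace the two by their band sum. The cover outside $D$ extends over the new tangle in $D$, since that tangle is a death followed by a birth. Repeating this gives an admissible cover.

**Step 3: adjusting the pairing.** After a band sum as in Step 2, the lifts of $e$ travel once around the lifts of the absorbed component. So on their way to the fork they are permuted by the monodromy of its longitude.

Add a small split Hopf link whose meridians have monodromies $c,c'\in C$ with complementary supports. The longitude of either component preserves each lift of local degree four. It permutes the $8k$ lifts of local degree one with cycle type $4^{2k}$.

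Absorb both components into $e$. In choosing each band, we may alter the identification of the fixed points of $\sigma$ by any permutation. If that permutation is odd, we multiply it by a 4-cycle of $\sigma$ to make it even. Thus we can permute the degree one lifts of $e$ by any product of two permutations of type $4^{2k}$, without changing the pairing of the thick cusps.

These products generate a nontrivial normal subgroup of $\mathrm{Alt}(8k)$, hence the whole group. That group is transitive on pairings of the thin cusps. ∎

## 5. Prescribing the total space

Let $f\colon Z'\to B$ be admissible, and put $\pi=\pi_1(B\setminus\Lambda)$. The *sheets* are the preimages of the basepoint.

For $g\in\pi$ and a sheet $u$, let $g_u$ be the homotopy class **in $Z'$**, rel endpoints, of the lift of $g$ starting at $u$. This lift ends at $ug$, and $(gh)_u=g_uh_{ug}$. Say that $g$ is *trivial at $u$* if $g_u$ is the class of the constant loop.

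By an *$e$-meridian* we mean any conjugate of a meridian of $e$ or of its inverse. Such an element is trivial at every sheet that it fixes. Every element of $C$ is the monodromy of an $e$-meridian. Simplicity of alternating groups then gives:

$(*)$ *Every even permutation fixing one or two given sheets is the monodromy of a product of $e$-meridians, each of which fixes those sheets.*

The next lemma says that two lifts of a loop can be controlled independently.

**Lemma 5.1.** *Let $u\ne w$ be sheets. Every element of $\pi_1(Z',u)$ equals $g_u$ for some $g\in\pi$ that is trivial at $w$.*

*Proof.* Call a class of paths from a sheet $x$ to a sheet $y$ *good* if it equals $g_x$ for some $g$ that is trivial at some sheet $z\notin\{x,y\}$.

The sheet $z$ may be replaced by any other $z'\notin\{x,y\}$. Indeed, by $(*)$ there is $h$ that is trivial at $x$ and $y$ and has $z'h=z$. Then $hgh^{-1}$ is trivial at $z'$, and $(hgh^{-1})_x=g_x$.

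It follows that a concatenation of two good classes is good: use the same auxiliary sheet for both. Every lift of an $e$-meridian is good, since it fixes $8k$ sheets. So every lift of an element of $N$, the normal subgroup generated by the $e$-meridians, is good.

It remains to show that every element of $\pi_1(Z',u)$ is such a lift. Let $H<\pi$ be the stabilizer of $u$, and let $H_0$ be the kernel of the surjection $H\to\pi_1(Z',u)$. Since $N$ is transitive on sheets, $\pi=NH$. Hence $NH_0$ is normal in $\pi$.

If $m$ is a meridian of an edge labelled $a$, then $m^a\in H_0$. So $NH_0=\pi$ by Lemma 4.1. Therefore $H=(N\cap H)H_0$, as required. ∎

We now single out two types of bands. Let $\sigma',\tau'$ each be a product of $2k-1$ disjoint 4-cycles, with disjoint supports in $\{7,\dots,d\}$. This is possible because $8(2k-1)\le d-6$. Put
$$\sigma=(1\,2\,3\,4)\,\sigma',\qquad \tau_{\rm I}=(1\,5\,3\,6)\,\tau',\qquad \tau_{\rm II}=(1\,3\,5\,6)\,\tau'.$$
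Types I and II are $(\sigma,\tau_{\rm I})$ and $(\sigma,\tau_{\rm II})$. On $\{1,\dots,6\}$ we have
$$\sigma\tau_{\rm I}=(1\,2\,6)(3\,4\,5),\qquad \sigma\tau_{\rm II}=(1\,2\,5\,6)(3\,4). \tag{2}$$

Let $\beta$ be a band of either type. The sheets 1 and 3 lie in a common cycle at both ends. So the lifts $\beta_1$ and $\beta_3$ share both ends, and they form an embedded annulus $A(\beta)\subset Z'$.

**Lemma 5.2.** *Let $A$ be any annulus in the interior of $Z'$. For each of the two types, there is a band $\beta$ of that type, with both ends on $e$, such that $A(\beta)$ is isotopic to $A$ in $Z'$.*

*Proof.* Start with any band of the required type, and use it to number the sheets at both ends. We alter the band away from its ends, keeping it narrow. During the first three steps we require only that the lifts starting on sheets 1 and 3 end on sheets 1 and 3 respectively. This is enough for $A(\beta)$ to be defined.

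Recall that two annuli with homotopic cores are related by isotopies, crossing changes and full twists. Two full twists can be added or removed by a crossing change.

**Step 1: the homotopy class.** Insert into the core of $\beta$ a loop given by Lemma 5.1, trivial on sheet 3 and arbitrary on sheet 1. Make the band embedded by general position. In this way we make the core of $A(\beta)$ homotopic to the core of $A$.

**Step 2: the parity of the framing.** Suppose that $A(\beta)$ and $A$ differ by an odd number of full twists, up to crossing changes. Isotope a segment of $\beta$ into a small ball about a point of $e$. Choose the route so that $\beta_1$ enters a component of the preimage of degree four, and $\beta_3$ enters a component of degree one.

Make this segment circle $e$ four extra times, with its width parallel to $e$. On the degree one component this adds four circular loops to $\beta_3$. On the other component, where $f$ has the form $(\zeta,s)\mapsto(\zeta^4,s)$, it adds one circular loop to $\beta_1$. Up to crossing changes, each loop is one full twist. So the parity changes, while the homotopy class does not.

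**Step 3: crossing changes.** Now $A$ is obtained from $A(\beta)$ by isotopies and finitely many crossing changes. We show that any one crossing change can be realized.

It is given by pushing a finger of $A(\beta)$ along an arc $\delta$, and through $A(\beta)$ at the far end of $\delta$. Slide both ends of $\delta$ into the middle part of $\beta_1$. By general position, $f$ embeds $\delta$, and $f(\delta)$ misses $\Lambda$ and meets $\beta$ only at its ends.

Let $\delta'$ be the lift of $f(\delta)$ that starts on $\beta_3$. It does not end on $\beta_1$, because distinct lifts have distinct endpoints. Suppose that it ends on $\beta_3$. Push a finger of $f(\delta)$ across $e$, so as to insert an $e$-meridian that fixes the sheet of $\delta$ and moves the sheet of $\delta'$. This changes $\delta$ only by an isotopy, and afterwards $\delta'$ does not end on $A(\beta)$.

Now perform the corresponding crossing change of $\beta$ along $f(\delta)$. Along $\delta$ it lifts to the required crossing change. Along $\delta'$ it pushes a finger of $\beta_3$ through a lift of $\beta$ that is not part of $A(\beta)$. That is merely an isotopy of $A(\beta)$.

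**Step 4: restoring the type.** Transport along $\beta$ is now an even permutation fixing 1 and 3. By $(*)$, we can make it the identity by inserting $e$-meridians that fix both sheets. Insert each one by pushing a finger of $\beta$ across $e$. On sheets 1 and 3 this lifts to two disjoint finger moves, so $A(\beta)$ changes by an isotopy. The band now has its original type. ∎

**Proposition 5.3.** *For every admissible cover there is an admissible cover with the same pairing whose total space is $Z$, rel boundary.*

*Proof.* Let $\beta$ be a band of type I or II with ends on $e$, and let $D^2\times I$ be its neighbourhood. Cut $B$ along $D^2\times\{\frac12\}$. Reglue by the power $\pm12$ of the Dehn twist about a curve parallel to $\partial D^2$. The result is $B$ again, with twelve full twists inserted in two strands of $e$.

The monodromy of $\partial D^2$ is $\sigma\tau$, and by (2) all its cycle lengths divide 12. So the regluing lifts. On a lift of the twisting curve of degree $\ell$, it is the power $\pm12/\ell$ of a Dehn twist. We obtain a new admissible cover. Its pairing is unchanged, because the regluing is the identity near $f^{-1}(\Lambda)$.

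By the Riemann–Hurwitz formula, all components of the preimage of the disc are discs, except for one annulus on the sheets $1,\dots,6$. Twisting on the disc components does not change the total space. The annulus has the same core as $A(\beta)$ and is transverse to $A(\beta)$ along it, so the two define the same framing.

By (2), the boundary circles of this annulus have degrees $3,3$ in type I and $4,2$ in type II. The total space is therefore cut along $A(\beta)$ and reglued by
$$\tfrac{12}{3}+\tfrac{12}{3}=8\qquad\text{or}\qquad\tfrac{12}{4}+\tfrac{12}{2}=9$$
Dehn twists, in whichever direction we choose.

By Lemma 5.2, both operations can be performed along any annulus. Nine twists along an annulus, followed by eight opposite twists along a parallel copy, give one twist. So we can perform every integral surgery, and (LW) finishes the proof. ∎

## 6. Making the exterior excellent

We need a form of Myers's theorem for branched covers.

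**Lemma 6.1.** *Let $f\colon W\to V$ be a branched cover of compact connected orientable 3-manifolds, where no component of $\partial W$ is a sphere. Every path in the complement of the branch set that joins two distinct points of $\partial V$ is homotopic there, rel endpoints, to a proper arc $\alpha$ such that $f^{-1}(\alpha)$ has excellent exterior.*

*Proof.* Choose a collar $\partial V\times I$ over which $f$ is a product. Triangulate the rest of $V$ so that the branch set lies in the 1-skeleton and the triangulation lifts to a triangulation. The *cells* are the tetrahedra of the barycentric subdivision, together with the prisms in the collar over its boundary triangles. A *wall* is a two-dimensional face of a cell that does not lie in $\partial V$. Cells and walls lift homeomorphically to $W$.

By adding detours that double back on themselves, make the path an embedded arc that crosses every wall at least three times. Apply (M1) in each cell, and let $\alpha$ be the resulting arc. Then $f^{-1}(\alpha)$ has excellent exterior in every cell of $W$.

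We assemble $W$ from its cells by successive gluings along surfaces made of walls. After a neighbourhood of $f^{-1}(\alpha)$ is removed, each component of a gluing surface has negative Euler characteristic.

Consider the boundary circles of these punctured surfaces. The meridians of $f^{-1}(\alpha)$ are essential, since no piece has a boundary sphere that is punctured just once. Any other boundary circle is inessential only if it bounds an unpunctured disc. Such a disc contains no wall, so it lies in $\partial W$. Thus (M2) applies to every gluing in which no boundary circle of the gluing surface bounds a disc in $\partial W$. The following sequence of gluings has this property.

1. Outside the collar, the barycentric star of each original vertex is a cone on a triangulated sphere or disc. Such a sphere or disc is shellable. So the star is built by adding one tetrahedron at a time along a disc.
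2. Add these stars one at a time. They are the 3-cells of the dual cell decomposition, so each meets the union of the earlier ones in a surface, possibly empty.
3. Cut each component of $\partial W$ along an essential simple closed edge path. Then cut along proper arcs of edges until only triangles remain. Such an arc always exists in a piece with more than one triangle: take one or both of the other sides of a triangle that has a boundary edge. Reverse these cuts and multiply by $I$. This builds the collar from its prisms.
4. Glue the collar to the rest along closed surfaces. ∎

Let $f\colon Z\to B$ be admissible. Let $V$ be the exterior of the free stems in $B$, and let $W=f^{-1}(V)$, the exterior of $t(f)$. The boundary of $W$ consists of the $F_i$ and of $\bar S$ with tubes attached. All its components have genus at least two.

**Proposition 6.2.** *We can change $f$, keeping it admissible with the same total space and the same pairing, so that $W$ is excellent.*

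*Proof.* Choose a band with ends on $e$ whose type $(\sigma,\tau)$ consists of permutations with complementary supports. A homotopy of its core in the complement of $\Lambda$ preserves this property. By Lemma 6.1, we may therefore assume that its neighbourhood $D=D^2\times I$ is such that
$$W_0=\overline{W\setminus f^{-1}(D)}$$
is excellent.

Remove from $(S^3,\Theta)$ a ball neighbourhood of one closed edge. What remains is a two-string tangle with exterior $X_\Theta$. Each string by itself is unknotted, by (Θ). Put this tangle in $D$ in place of the two vertical strands, joining the same endpoints. Add full twists at one end until the two strings have linking number zero. The twists change neither the exterior nor the unknottedness of each string.

Since $\sigma$ and $\tau$ commute, the cover extends over the new tangle. Each component of the preimage of $D$ is a four-fold cyclic cover branched over just one string. That string is unknotted, so the component is a ball, as it was before. Hence the total space is still $Z$.

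In each such ball, the lifts of the other string join the same boundary points as before, because the linking number is zero. So the pairing is unchanged.

The new exterior is the union of $W_0$ and unbranched covers of $X_\Theta$, all of which are excellent. They are glued along covers of a four-holed sphere. On either side, the boundary circles of these covers are essential, since they cut the boundary into annuli and surfaces of negative Euler characteristic. Now (M2) applies. ∎

## 7. Proof of Theorem 3.2

Propositions 4.3, 5.3 and 6.2 give an admissible cover $f\colon Z\to B$ such that $t=t(f)$ satisfies (1) and has excellent exterior $W$. Apply (H), taking $Q$ to be the tubes about $t$. This gives $Z\setminus t$ a complete finite-volume hyperbolic metric with totally geodesic boundary.

**The boundary metric.** Regard $V$ as an orbifold whose singular edges have the orders given by their labels. Then $W\to V$ is an orbifold covering. Let $\widehat W\to W$ be a finite cover that is regular over $V$, with deck group $G$. Give it the lifted metric, with the lifted tubes as cusps. By (H), each element of $G$ is homotopic to an isometry through maps preserving the boundary and the cusps.

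Let $F$ be a geodesic boundary component of $Z\setminus t$, lying over $T\in\{P,T_1,\dots,T_r\}$. Let $\widehat F$ be a component of its preimage in $\widehat W$. The stabilizer of $\widehat F$ in $G$ has quotient $T$. It fixes the point of the Teichmüller space of $\widehat F$ given by the induced metric.

The fixed set of this finite group is the Teichmüller space of $T$, which is a single point. So the induced metric on $\widehat F$ is isotopic to the metric pulled back from $T$. Passing to a finite cover is injective on Teichmüller spaces, so the same holds for $F$. After an isotopy supported near the boundary, we obtain (2).

**The trace field.** By the same rigidity, the holonomy of $\pi_1\widehat W$ extends uniquely to a homomorphism
$$\rho\colon\pi_1^{\rm orb}(V)\to\mathrm{PSL}_2(\mathbb C).$$
Its image contains the holonomy group of $Z\setminus t$ with finite index.

Let $x$ be a meridian of the extra stem. It has order $n$, and its image in $G$ is nontrivial because $\pi_1\widehat W$ is torsion-free. Suppose that $\rho(x)=1$. Then this deck transformation preserves a geodesic boundary component and is homotopic to the identity on it. A periodic homeomorphism of a hyperbolic surface that is homotopic to the identity is the identity. So the deck transformation is trivial, a contradiction.

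Since $n$ is prime, $\rho(x)$ has order $n$. The trace of $\rho(x)^2$ therefore generates $\mathbb Q(\cos(2\pi/n))$. The invariant trace field of a finitely generated non-elementary group is unchanged on passing to a subgroup of finite index [MaR, §3.3]. This proves (3), and completes the proofs of Theorems 3.2, B and A. ∎
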